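\documentclass[12pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Pf}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dist}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}

\title{\textbf{Scaling limit of critical percolation clusters\\ of prescribed size in high dimensions}}
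\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study critical percolation on a unimodular transitive graph satisfying the triangle condition, such as $\Z^d$ with $d\ge 11$ or a sufficiently spread-out lattice with $d>6$. We show that the $j$-th discrete derivative of the probability that the cluster has exactly $n$ vertices is $O(n^{-3/2-j})$, and that this remains true jointly with the backbone spanned by finitely many uniform vertices. It follows that the scaling limits of the cluster conditioned to have at least $n$ vertices persist when it is conditioned to have exactly $n$ vertices. Together with the recent super-Brownian limit theorems, this proves the conjecture of Hara and Slade that the high-dimensional critical cluster of size $n$ rescales to integrated super-Brownian excursion. We also obtain the pointwise asymptotics of the cluster size distribution for sufficiently spread-out models in every dimension $d>6$.
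\end{abstract}

\tableofcontents

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite transitive graph, with root $o$. We take $G$ to be unimodular, as every Cayley graph is. We write $\Pf_p$ for the law of Bernoulli bond percolation on $G$, and $\Pf=\Pf_{p_c}$ for the critical law. The open cluster of $o$, viewed as a subgraph of $G$, is denoted by $\C$, and its number of vertices by $|\C|$. Our main examples have vertex set $\Z^d$, with either the nearest-neighbour edges or the \emph{spread-out} edges $\{x,y\}$, $0<\|x-y\|_\infty\le L_0$. In these examples, given a constant $\sigma>0$, we set
\[
\mu_n=\frac1n\sum_{x\in\C}\delta_{x/(\sigma n^{1/4})}.
\]

Hara and Slade \cite{HS98,HS00b} conjectured that above six dimensions, for a suitable $\sigma$, the measure $\mu_n$ conditioned on $|\C|=n$ converges in law to integrated super-Brownian excursion (ISE), which we denote by $\I^{=1}$. They proved the convergence of the first two moment measures for the nearest-neighbour model in very high dimension. The super-Brownian limit of a high-dimensional cluster conditioned to be \emph{large} was recently established by Blanc-Renaudie and Hutchcroft \cite{BH}; see also Cabezas, Croydon, Fribergh and Kawamoto \cite{CCFK}. We use it in the following form: there is $\sigma\in(0,\infty)$ such that
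\begin{equation}\label{eq:SB}
\mu_n\overset{(d)}{\longrightarrow}\I^{\ge1}\qquad\text{under }\Pf(\,\cdot\mid|\C|\ge n),
\end{equation}
for the weak topology on finite measures. Here $\I^{\ge 1}$ is the total occupation measure of a super-Brownian excursion conditioned to have mass at least one (see Section~\ref{sec:limits}).

A statement such as \eqref{eq:SB} does not by itself control any single value of the size. It is compatible, for instance, with clusters of even and odd size having different shapes. The purpose of this paper is to pass from \eqref{eq:SB} to the exact conditioning of the conjecture. This is achieved in Theorem~\ref{thm:ISE}, whose proof is completed in Section~\ref{sec:conditioning}.

The following assumption is in force in all that follows.

\begin{assumption}\label{ass}
There is $C_0\in[1,\infty)$ such that, for all $n\ge1$ and $\eps\in(0,p_c]$,
\[
C_0^{-1}n^{-1/2}\le\Pf(|\C|\ge n)\le C_0n^{-1/2}\qquad\text{and}\qquad \E_{p_c-\eps}[|\C|]\le C_0\eps^{-1}.
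\]
\end{assumption}

\begin{remark}
Assumption~\ref{ass} follows from the triangle condition \cite{AN,BA,Hut22}. It therefore holds for the nearest-neighbour model when $d\ge11$ \cite{HS90,FH}, for sufficiently spread-out models when $d>6$ \cite{HS90}, and on nonamenable Gromov hyperbolic Cayley graphs \cite{Hut19}.
\end{remark}

Our first result concerns the size alone. We write $\Delta u(n)=u(n+1)-u(n)$.

\begin{theorem}\label{thm:size}
\begin{enumerate}[(a)]
\item For every $j\ge0$ there is $C_j<\infty$ such that, for all $n\ge1$,
\[
\big|\Delta^j\,\Pf(|\C|=n)\big|\le C_j\,n^{-3/2-j}.
\]
\item Suppose in addition that
\begin{equation}\label{eq:RV}
\frac{\Pf(|\C|\ge tn)}{\Pf(|\C|\ge n)}\underset{n\to\infty}{\longrightarrow}t^{-1/2}\qquad\text{for every }t\ge1.
\end{equation}
Then $\Pf(|\C|=n)\sim\Pf(|\C|\ge n)/(2n)$ as $n\to\infty$.
\end{enumerate}
\end{theorem}

Condition \eqref{eq:RV} is a consequence of \eqref{eq:SB}. It is also known directly for sufficiently spread-out models with $d>6$, where Hara and Slade \cite{HS00a} proved that $\E[|\C|z^{|\C|}]$ is asymptotic to a positive multiple of $(1-z)^{-1/2}$ as $z\uparrow1$. Karamata's Tauberian theorem turns this into $\Pf(|\C|\ge n)\sim An^{-1/2}$ for some $A>0$. For these models we thus obtain
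\[
\Pf(|\C|=n)\sim \tfrac12A\,n^{-3/2}.
\]
To our knowledge, such an asymptotic was previously available on $\Z^d$ only for the nearest-neighbour model in very high dimension \cite{HS00b}, and the upper bound in (a) with $j=0$ was not known to follow from the triangle condition.

The next result adds the geometry of the cluster, and needs some notation. Given $\bx=(x_1,\dots,x_r)\in\C^r$, the \emph{backbone} $\Sk(\bx)$ consists of the list $\bx$ together with the subgraph of $G$ formed by all open self-avoiding paths whose endpoints both lie in $\{o,x_1,\dots,x_r\}$. Given $\C$, let $\bX=(X_1,\dots,X_r)$ be independent uniform vertices of $\C$. An \emph{observable of order $r$} is a random variable of the form
\begin{equation}\label{eq:obs}
F=f(\Sk(\bX))\prod_{y\in\C}g(\Sk(\bX,y)),
\end{equation}
where $f$ is any function with values in $[-1,1]$ and $g$ is any function with values in $\{0,1\}$. The first factor can record the positions of the sampled vertices and their mutual distances in $\C$. The second can express, for example, that every vertex of $\C$ is close to a sampled vertex.

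\begin{theorem}\label{thm:smooth}
For all $r,j\ge0$ there is $C_{r,j}<\infty$ such that, for every observable $F$ of order $r$ and every $n\ge1$, the sequence $u_F(n)=\E[F\one_{\{|\C|=n\}}]$ satisfies
\[
|\Delta^ju_F(n)|\le C_{r,j}\,n^{-3/2-j}.
\]
\end{theorem}

We now state the two results on exact conditioning. The first concerns the cluster as a subset of $\R^d$.

\begin{theorem}\label{thm:ISE}
Suppose that $G$ is a nearest-neighbour or spread-out lattice on $\Z^d$ for which \eqref{eq:SB} holds. Then
\[
\mu_n\overset{(d)}{\longrightarrow}\I^{=1}\qquad\text{under }\Pf(\,\cdot\mid|\C|=n).
\]
If \eqref{eq:SB} holds jointly with the Hausdorff convergence of the supports, then so does this convergence.
\end{theorem}

In particular, the conjecture of Hara and Slade holds for all the high-dimensional models covered by \cite{BH} or \cite{CCFK}. The second result concerns the cluster as a metric space. Let $\dist$ be the graph distance or the effective resistance in $\C$, and let $\nu$ be the counting measure on its vertices. We write $\T^{=1}$ and $\T^{\ge1}$ for the Brownian continuum random tree with mass one and with mass at least one.

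\begin{theorem}\label{thm:CRT}
Let $\gamma>0$. Suppose that, under $\Pf(\,\cdot\mid|\C|\ge n)$, the space $(\C,\gamma n^{-1/2}\dist,n^{-1}\nu,o)$ converges in law to $\T^{\ge1}$ for the pointed Gromov--Hausdorff--Prokhorov (GHP) topology. Then under $\Pf(\,\cdot\mid|\C|=n)$ it converges in law to $\T^{=1}$ for the same topology.
\end{theorem}

\begin{remark}
Theorems~\ref{thm:size}(a) and~\ref{thm:smooth} use nothing beyond Assumption~\ref{ass}. Theorems~\ref{thm:ISE} and~\ref{thm:CRT} take the limit for large clusters as an input, which we do not reprove; see \cite[Sections 5 and 6]{BH} for the intrinsic metrics and the stronger topologies. On a general graph we obtain a pointwise \emph{lower} bound on $\Pf(|\C|=n)$ only under \eqref{eq:RV}.
\end{remark}

\paragraph{Motivation and earlier work.}
The scaling theory of percolation is traditionally formulated in terms of clusters of a given size, and the exponent $\delta$ is defined by the relation $\Pf(|\C|=n)\approx n^{-1-1/\delta}$; see \cite[Chapter 9]{Gri}. Rigorous mean-field theory mostly gives tails and generating functions instead. The Tauberian theorems that would recover individual probabilities need a regularity hypothesis, such as monotonicity, which is not known to hold. Hara and Slade \cite{HS00b} overcame this in very high dimension by carrying out the lace expansion with a complex magnetic field, in the spirit of the work of Derbez and Slade on lattice trees \cite{DS}. The pattern theorem of Madras \cite{Mad} compares sizes at a bounded distance from each other, whereas we need to compare sizes at a distance of order $n$.

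Our starting point is the work of Archer and Lions \cite{AL} on quenched critical percolation on Galton--Watson trees. They also pass from size at least $n$ to size exactly $n$, building on Le Gall \cite{LG} and Kortchemski \cite{Kor}. They condition on a portion of the cluster that determines its macroscopic shape. The remaining mass is a sum of conditionally independent terms, and a local limit theorem shows that the chance of reaching exactly $n$ depends only weakly on that portion. We adapt this idea to graphs with cycles.

\paragraph{Sketch of proof.}
In \cite{AL} the cluster is cut at a given generation. On $\Z^d$ the parts beyond such a cut interact, and a local limit theorem for their sizes is the very thing we wish to prove. We therefore cut along dangling ends, in a way that depends on a scale $M$. Conditionally on a suitable sigma-algebra, the cluster is a known core together with a known family of pieces, each of which is attached to the core or not according to an independent coin toss. This independence is exact. The construction is reminiscent of the ghost field decompositions of Aizenman and Barsky \cite{AB}, and we use it as Bernoulli parts are used in local limit theorems for independent sums \cite{McD}. If many pieces have size about $M$ and have non-degenerate coins, then the characteristic function of $|\C|$ is small at frequencies of order $1/M$.

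The main task is to produce these pieces with a failure probability smaller than any power of $M/n$, since an exceptional event could concentrate on a single value of the size. We do this using only the upper bounds in Assumption~\ref{ass}. Deleting each edge with probability of order $M^{-1/2}$ breaks $\C$ into slightly subcritical clusters. Those much smaller or much larger than $M$ cannot account for the mass of $\C$, so there must be many of size about $M$. In a depth-first exploration, a positive fraction of these have few descendants. Finally, such a part of $\C$ rarely touches the rest along much more than $\sqrt M$ edges of $G$. We prove this with the martingale of Aizenman, Kesten and Newman \cite{AKN}, combined with mass transport as in Hutchcroft's two-ghost inequality \cite{Hut20}. This bound shows both that many of these parts hang by one edge and that their coins are not too biased.

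\paragraph{Organisation.}
Section~\ref{sec:background} collects background and one martingale estimate. In Section~\ref{sec:law} we introduce the decomposition and prove Theorems~\ref{thm:size} and~\ref{thm:smooth}, given two propositions on the number of pieces. These are proved in Section~\ref{sec:pieces}, with two computations left to the Appendix. Theorems~\ref{thm:ISE} and~\ref{thm:CRT} are deduced in Section~\ref{sec:conditioning}.

\section{Background}\label{sec:background}

From now on $p=p_c$, which lies in $(0,1)$ by Assumption~\ref{ass}, and $D$ is the degree of $G$. The cluster of a vertex $x$ is denoted by $\C_x$. For $S\subset V$, the graph $G\setminus S$ is the subgraph induced by $V\setminus S$. For disjoint $S,S'\subset V$, we let $\partial(S,S')$ be the number of edges of $G$ between $S$ and $S'$, whatever their states. The constants $c,C\in(0,\infty)$ may change from line to line. They depend only on $G$ and, in Sections~\ref{sec:law} and~\ref{sec:conditioning}, on $r$ and $j$.

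\subsection{Mean-field critical percolation}

Assumption~\ref{ass} implies that all critical clusters are almost surely finite. By summation by parts it also gives, for $t>0$ and $r\ge1$,
\begin{equation}\label{eq:moments}
\E[|\C|\wedge t]\le C\sqrt t,\qquad \E[|\C|^r\one_{\{|\C|\le t\}}]\le Ct^{r-1/2},\qquad \E[|\C|^re^{-|\C|/t}]\le Ct^{r-1/2}.
\end{equation}
By monotonicity, the first bound also holds for the cluster of any vertex in any subgraph of $G$, at any parameter at most $p$.

We will use two classical facts. The tree-graph inequality of Aizenman and Newman \cite{AN} states that, for $p'<p$ and $k\ge2$,
\begin{equation}\label{eq:tree}
\E_{p'}[|\C|^k]\le(2k-3)!!\;\E_{p'}[|\C|]^{2k-1}.
\end{equation}
The mass-transport principle \cite[Chapter 8]{LP} states that $\E\sum_y\phi(o,y)=\E\sum_u\phi(u,o)$ whenever $\phi$ is a non-negative function of two vertices and of the configuration that is invariant under the diagonal action of the automorphisms of $G$. This is our only use of unimodularity.

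Table~\ref{table} summarises how the two conditionings compare.

\begin{table}[h]
\centering
\begin{tabular}{c|c}
\textbf{Size at least $n$} & \textbf{Size exactly $n$}\\ \hline
$\Pf(|\C|\ge n)\le Cn^{-1/2}$ & $\Pf(|\C|=n)\le Cn^{-3/2}$\\
$\Pf(|\C|\ge n)\sim An^{-1/2}$ & $\Pf(|\C|=n)\sim\frac12An^{-3/2}$\\
$\mu_n\to\I^{\ge1}$ & $\mu_n\to\I^{=1}$\\
GHP convergence to $\T^{\ge1}$ & GHP convergence to $\T^{=1}$
\end{tabular}
\caption{Under Assumption~\ref{ass}, we derive each statement on the right from the one on its left.}\label{table}
\end{table}

\subsection{The continuum limits}\label{sec:limits}

The tree $\T^{=1}$ is the compact rooted real tree coded by a Brownian excursion of duration one \cite{Ald3}. It carries a probability measure of full support. The measure $\I^{=1}$ is the image of this probability measure under a $d$-dimensional Brownian motion indexed by $\T^{=1}$ \cite{AldISE}, and has compact support. The choice of normalisation affects only $\sigma$ and $\gamma$.

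Let $\zeta$ be independent of these objects, with $\Pf(\zeta>t)=t^{-1/2}$ for $t\ge1$. Then $\T^{\ge1}$ is obtained from $\T^{=1}$ by multiplying distances by $\zeta^{1/2}$ and mass by $\zeta$. Likewise, $\I^{\ge1}$ is obtained from $\I^{=1}$ by dilating space by $\zeta^{1/4}$ and multiplying mass by $\zeta$. This is the usual decomposition of the It\^o measure according to the duration of the excursion.

\subsection{A martingale estimate}

If $B$ is a finite open cluster of a subgraph $H$ of $G$, we set
\[
\Phi_H(B)=\sum_{\substack{\text{edges $\mathsf e$ of }H\\ \text{touching }B}}\big(\one_{\{\mathsf e\text{ is open}\}}-p\big).
\]

\begin{lemma}\label{lem:mart}
Let $H$ be a subgraph of $G$, let $y$ be a vertex of $H$, and let $B$ be the open cluster of $y$ in $H$. For all $m\ge1$ and $k>0$,
\[
\Pf\big(|B|\le m,\ |\Phi_H(B)|\ge k\big)\le C\sqrt m\,k^{-2}e^{-ck^2/m}.
\]
\end{lemma}

\begin{proof}
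Explore $B$ one edge at a time, and let $T\le D|B|$ be the number of edges revealed. The partial sums in the definition of $\Phi_H(B)$, extended after time $T$ by independent variables, form a random walk $S$ with centred increments bounded by $1$. We have $S_T=\Phi_H(B)$. Let $\tau$ be the first time at which $|S|\ge k/2$. The event in question implies $\tau\le T\le Dm$. By optional stopping and \eqref{eq:moments},
\[
\Pf(\tau\le T\wedge Dm)\le4k^{-2}\,\E[T\wedge Dm]\le C\sqrt m\,k^{-2}.
\]
This is enough if $k<4$. If $k\ge4$, the walk must also move by at least $k/4$ within $Dm$ steps after time $\tau$. By the strong Markov property and the maximal form of Hoeffding's inequality, this has conditional probability at most $2e^{-k^2/(32Dm)}$.
\end{proof}

\section{The law of the size}\label{sec:law}

\subsection{Proof strategy}

We begin with the decomposition, which depends on parameters $\eps\in(0,p]$ and $h\in(0,1)$. Independently, each edge is declared \emph{firm} with probability $p-\eps$, \emph{weak} with probability $\eps$, and \emph{closed} with probability $1-p$. An edge is open if it is firm or weak, so the open edges have law $\Pf$. Independently of this, each vertex is coloured \emph{green} with probability $h$.

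A \emph{bridge} is an edge of $\C$ whose removal disconnects $\C$. Its \emph{far side} is the resulting component that does not contain $o$. Any two far sides are nested or disjoint. A bridge is \emph{loose} if it is weak and its far side has no green vertex.

The \emph{core} $\K$ is the set of vertices of $\C$ that are not in the far side of any loose bridge. A \emph{piece} is an open cluster $B$ of $G\setminus\K$ that has no green vertex and satisfies $\partial(B,\K)\ge1$. We say that $B$ is \emph{attached} if $B\subset\C$, and we let $\xi_B$ be the indicator of this event. The attached pieces are precisely the maximal far sides of loose bridges.

If $B$ is attached, let $\mathsf e_B$ be its bridge. Otherwise, choose $\mathsf e_B$ uniformly among the edges between $B$ and $\K$, using independent extra randomness. Let $\A$ be the sigma-algebra generated by $\K$, the colours, the states of all edges that do not join $\K$ to its complement, and the edges $\mathsf e_B$. The family of pieces is finite and $\A$-measurable.

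\begin{lemma}\label{lem:coins}
Conditionally on $\A$, the variables $\xi_B$ are independent, and $\xi_B$ has mean
\begin{equation}\label{eq:q}
q_B=\frac{\eps\,\partial(B,\K)}{1-p+\eps\,\partial(B,\K)}.
\end{equation}
The graph $\C$ consists of the core with its open edges, together with each attached piece $B$, its open edges, and the edge $\mathsf e_B$.
\end{lemma}

\begin{proof}
Fix a finite set $S\ni o$. We claim that $\K=S$ if and only if the following two conditions hold.
\begin{enumerate}[(i)]
\item The open edges inside $S$ form a connected graph on $S$, and this graph has no loose bridge.
\item Each open cluster of $G\setminus S$ is joined to $S$ by at most one open edge. If there is such an edge, then it is weak and the cluster has no green vertex.
\end{enumerate}
If $\K=S$, then (ii) and the connectivity in (i) follow from the description of $\C\setminus\K$ as a union of maximal far sides. Next, suppose that (ii) holds and that $S$ is connected. The open edges leaving $S$ are then loose bridges of $\C$. An edge inside $S$ is a loose bridge of $\C$ exactly when it is a loose bridge of the graph on $S$, because the clusters hanging from $S$ create no cycle through $S$ and contain no green vertex. The claim follows.

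Now condition on the colours and on the states of all edges not joining $S$ to its complement. This determines (i), while (ii) constrains the edges leaving $S$ separately for each cluster of $G\setminus S$. Consider a cluster with no green vertex and with $k\ge1$ edges to $S$. The configuration in which these are all closed has weight $(1-p)^k$, and each of the $k$ other allowed configurations has weight $\eps(1-p)^{k-1}$. This gives independence between pieces, as well as \eqref{eq:q}. It also shows that $\mathsf e_B$ is uniform and independent of $\xi_B$, so conditioning further on the edges $\mathsf e_B$ does not change the law of the $\xi_B$.
\end{proof}

The amount of randomness carried by the pieces in a given range of sizes is measured by
\[
\V(s,t)=\sum_{B:\ s\le|B|\le t}q_B(1-q_B).
\]
The two propositions below say that this is large whenever $\C$ is large. The first will handle low frequencies, and the second high frequencies. We set $M_0=\max(2,p^{-2})$.

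\begin{proposition}\label{prop:large}
There is $a\in(0,1)$ such that the following holds for every $R>0$, with a constant $C_R<\infty$. Let $M\ge M_0$ and $\ell\ge1$, and take $\eps=M^{-1/2}$ and $h=1/M$. Then
\[
\Pf\Big(\ell M\le|\C|\le\ell^3M,\ \ \V(aM,\ell^{1/10}M)<\ell^{1/2}\Big)\le C_R\,M^{-1/2}\ell^{-R}.
\]
\end{proposition}

\begin{proposition}\label{prop:small}
Take $\eps=p$ and $h=1/2$. There are $c,C\in(0,\infty)$ such that, for all $N\ge1$,
\[
\Pf\big(|\C|\ge N,\ \V(1,1)<cN\big)\le Ce^{-cN}.
\]
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:smooth}, given Propositions~\ref{prop:large} and~\ref{prop:small}}

An observable of order $r$ is also one of any higher order, since the backbone of a list determines the backbone of any sublist. We may therefore assume that $r\ge10j+21$. As $|u_F|\le1$, we may also assume that $n$ is large. For $\theta\in[-\pi,\pi]$, set $z=e^{-1/n+\ii\theta}$ and
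\[
\Psi(\theta)=\sum_{k\ge1}k^ru_F(k)z^k=\E\Big[z^{|\C|}\sum_{\bx\in\C^r}f(\Sk(\bx))\prod_{y\in\C}g(\Sk(\bx,y))\Big].
\]

\paragraph{Step 1: averaging over the coins.}
Take any $\eps$ and $h$, and define
\[
\V_\theta=\sum_{B:\ |B|\le n,\ |\theta||B|\le\pi}q_B(1-q_B)\,\theta^2|B|^2.
\]
We claim that
\begin{equation}\label{eq:Psi}
|\Psi(\theta)|\le C\,\E\big[|\C|^re^{-|\C|/n}e^{-c\V_\theta}\big].
\end{equation}

Let $\C^+$ be the $\A$-measurable graph obtained by attaching every piece $B$ to the core through $\mathsf e_B$. A self-avoiding path in $\C^+$ can visit a piece only if one of its endpoints lies there. Hence the backbone of any list of vertices of $\C$ is the same in $\C$ and in $\C^+$.

For a list $\bx$ of $r$ vertices of $\C^+$, let $J(\bx)$ be the set of pieces that it meets. For a set $S$ of vertices of $\C^+$, let $g_\bx(S)=\prod_{y\in S}g(\Sk(\bx,y))$, with backbones computed in $\C^+$. By Lemma~\ref{lem:coins}, the conditional expectation given $\A$ of the random variable defining $\Psi(\theta)$ is
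\begin{equation}\label{eq:product}
\sum_{\bx}f(\Sk(\bx))\,g_\bx(\K)z^{|\K|}\prod_{B\in J(\bx)}q_B\,g_\bx(B)z^{|B|}\prod_{B\notin J(\bx)}\big(1-q_B+q_B\,g_\bx(B)z^{|B|}\big).
\end{equation}
When $f=g=1$ and $\theta=0$, this expression equals $\E[|\C|^re^{-|\C|/n}\mid\A]$. In general, the modulus of each factor is at most its value in that special case.

We gain more from each piece $B\notin J(\bx)$ that appears in $\V_\theta$. Write $q=q_B$, $t=e^{-|B|/n}\in[e^{-1},1]$ and $\varphi=\theta|B|\in[-\pi,\pi]$. Since $1-q+qt\le1$, we have
\[
\frac{|1-q+qte^{\ii\varphi}|^2}{(1-q+qt)^2}\le1-2q(1-q)t(1-\cos\varphi)\qquad\text{and}\qquad\frac{1-q}{1-q+qt}\le1-qt.
\]
Whether $g_\bx(B)$ is $1$ or $0$, the corresponding factor in \eqref{eq:product} therefore gains $\exp(-cq(1-q)\varphi^2)$. The set $J(\bx)$ has at most $r$ elements, and each term of $\V_\theta$ is at most $\pi^2/4$. This proves \eqref{eq:Psi}.

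\paragraph{Step 2: decay of $\Psi$.}
Set $\ell=n|\theta|$. We show that
\begin{equation}\label{eq:decay}
|\Psi(\theta)|\le Cn^{r-1/2}(1+\ell)^{-j-2}.
\end{equation}
For $\ell\le1$ this follows from \eqref{eq:moments}.

Suppose next that $1\le\ell\le n^{2/3}$. We use the parameters of Proposition~\ref{prop:large} with $M=n\ell^{-11/10}$, which is at least $n^{4/15}\ge M_0$. Then $\ell^{1/10}M=1/|\theta|\le n$ and $|\theta|M=\ell^{-1/10}$, so that
\[
\V_\theta\ge a^2\ell^{-1/5}\,\V,\qquad\text{where }\V=\V(aM,\ell^{1/10}M).
\]
We split the expectation in \eqref{eq:Psi} into four parts.
\begin{itemize}
\item By \eqref{eq:moments}, the event $|\C|<\ell M=n\ell^{-1/10}$ contributes at most $Cn^{r-1/2}\ell^{-(r-1/2)/10}$.
\item Since $\ell^3M\ge n\ell$, the event $|\C|>\ell^3M$ contributes at most $e^{-\ell/2}\E[|\C|^re^{-|\C|/(2n)}]$, which is at most $Cn^{r-1/2}e^{-\ell/2}$.
\item The event in Proposition~\ref{prop:large}, with $R=j+3$, contributes at most $Cn^rM^{-1/2}\ell^{-j-3}$, which is at most $Cn^{r-1/2}\ell^{-j-2}$.
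\item Outside these three events we have $\V\ge\ell^{1/2}$, and the contribution is at most $Cn^{r-1/2}\exp(-c\ell^{3/10})$.
\end{itemize}
As $(r-1/2)/10\ge j+2$, this gives \eqref{eq:decay}.

Suppose finally that $n^{2/3}\le\ell\le\pi n$. We use Proposition~\ref{prop:small} with $N=n^{5/6}$. Here $\V_\theta\ge\theta^2\V(1,1)\ge n^{-2/3}\V(1,1)$, and a similar splitting gives
\[
|\Psi(\theta)|\le CN^{r-1/2}+Cn^re^{-cN}+Cn^{r-1/2}e^{-cn^{1/6}}\le Cn^{r-1/2}\,n^{-(r-1/2)/6}.
\]
This again implies \eqref{eq:decay}.

\paragraph{Step 3: Fourier inversion.}
The sequence $v(k)=k^re^{-k/n}u_F(k)$, extended by zero to $k\le0$, has Fourier transform $\Psi$. By \eqref{eq:decay}, for all $k$ and all $0\le i\le j$,
\[
|\Delta^iv(k)|\le\frac1{2\pi}\int_{-\pi}^\pi|\theta|^i|\Psi(\theta)|\,d\theta\le Cn^{r-3/2-i}.
\]
The sequence $w(k)=k^{-r}e^{k/n}$ satisfies $|\Delta^iw(k)|\le Cn^{-r-i}$ for $n\le k\le n+j$ and $0\le i\le j$. Since $u_F=vw$, the discrete Leibniz rule gives $|\Delta^ju_F(n)|\le Cn^{-3/2-j}$. None of the constants depends on $f$ or $g$. \qed

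\subsection{Proof of Theorem~\ref{thm:size}}

Part (a) is the case $F=1$ of Theorem~\ref{thm:smooth}. For part (b), fix $\delta\in(0,1)$. Part (a) with $j=1$ shows that, for $n\ge1/\delta$,
\[
\Big|\Pf\big(n\le|\C|<(1+\delta)n\big)-\lceil\delta n\rceil\,\Pf(|\C|=n)\Big|\le C\delta^2n^{-1/2}.
\]
We divide by $\delta\,\Pf(|\C|\ge n)\ge c\delta n^{-1/2}$ and use \eqref{eq:RV} to get
\[
\limsup_{n\to\infty}\Big|\frac{n\,\Pf(|\C|=n)}{\Pf(|\C|\ge n)}-\frac{1-(1+\delta)^{-1/2}}{\delta}\Big|\le C\delta.
\]
Letting $\delta\downarrow0$ gives the result. \qed

\section{Counting the pieces}\label{sec:pieces}

\subsection{Exploring the cluster}\label{sec:explore}

We call the clusters of firm edges \emph{blobs}, and we explore $\C$ one blob at a time, in depth-first order. The explored set is denoted by $U$ and is initially empty. To \emph{add} the blob of a vertex $y\notin U$, we reveal which edges of $G\setminus U$ touching this blob are firm, and we include the blob in $U$. For the edges that are not firm, we do not yet reveal whether they are weak or closed. An edge from $U$ to its complement is \emph{pending} as long as this has not been revealed.

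We start by adding the blob of $o$. At each step, we take the most recently added blob that still has a pending edge, and we reveal the state of its first pending edge in some fixed order. If this edge is weak, we add the blob of its outer endpoint. We stop when no edge is pending. At that time $U$ is the vertex set of $\C$, and the number $T$ of steps satisfies $T\le D|\C|$.

At any time, given what has been revealed, the edges of $G\setminus U$ have their original law. Independently, each edge of which we know only that it is not firm is weak with probability
\[
\bar\eps=\frac{\eps}{1-p+\eps}\le\frac{\eps}{1-p}.
\]

Suppose that a blob other than that of $o$ is added when the explored set is $U$. Its \emph{branch} is the open cluster of $G\setminus U$ that contains it. By the depth-first rule, the whole branch is explored before any other pending edge from $U$ is examined.

We say that a set $B\subset\C\setminus\{o\}$ is \emph{removable} if each of $B$ and $\C\setminus B$ is connected by the open edges inside it, and all open edges between the two sets are weak. Attached pieces are removable. So are branches, because open edges can leave a branch only towards the set $U$ explored before it, and the blobs added after it are reached from blobs outside it.

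\subsection{Two lemmas}

In this subsection and the next, $M\ge M_0$ and $\eps=M^{-1/2}$. The first lemma shows that a large cluster must contain many blobs of size comparable to $M$.

\begin{lemma}\label{lem:medium}
There are constants $0<a<1<b<\infty$ with the following property. Call a blob \emph{medium} if its size is in $[aM,bM]$. Then for all $L\ge1$,
\[
\Pf\Big(LM\le|\C|\le2LM,\ \ \C\text{ contains fewer than }\tfrac{L}{2b}\text{ medium blobs}\Big)\le CM^{-1/2}e^{-cL}.
\]
\end{lemma}

\begin{proof}
Let $Z$ have the law of $|\C|$ under $\Pf_{p-\eps}$, and set
\[
\vartheta=\frac1{8C_0^2M},\qquad\psi(y)=(y\wedge aM)+y\one_{\{y>bM\}}.
\]
The function $\psi$ is non-decreasing, and $\psi(y)\ge y$ for $y\notin[aM,bM]$. By Lemma~\ref{lem:A1},
\[
\E[e^{\vartheta\psi(Z)}-1]\le C\vartheta\sqrt M\,(\sqrt a+1/b),
\]
with $C$ independent of $a$ and $b$. We fix $a$ small and $b$ large so that $\bar\eps$ times the right-hand side is at most $\alpha:=\vartheta/(8D)$.

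Let $Y_0$ be the size of the blob of $o$. For $t\ge1$, let $Y_t$ be the size of the blob added at step $t$, with $Y_t=0$ if none is added or if $t>T$. Given the past, a blob is added at a given step with probability $\bar\eps$, and its size is then stochastically dominated by $Z$. Hence the conditional expectation of $e^{\vartheta\psi(Y_t)}-1$ is at most $\alpha\one_{\{T\ge t\}}$.

Put $N=LM$, $k=\lfloor2DN\rfloor$ and $S=\sum_{t=0}^k\psi(Y_t)$. By \eqref{eq:moments} we have $\E[T\wedge k]\le C\sqrt N$, so Lemma~\ref{lem:A2} gives
\[
\E[e^{\vartheta S}-1]\le\big(CM^{-1/2}+C\alpha\sqrt N\big)e^{\alpha k}\le CM^{-1/2}\sqrt L\,e^{\vartheta N/4}.
\]
On the event in the statement, $T\le k$ and the medium blobs contain fewer than $N/2$ vertices in total, so $S\ge N/2$. Since $\vartheta N=L/(8C_0^2)$, Markov's inequality applied to $e^{\vartheta S}-1$ concludes the proof.
\end{proof}

The second lemma bounds the number of edges of $G$ between a removable set and the rest of the cluster.

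\begin{lemma}\label{lem:contact}
There is $C_1\ge1$ such that the following holds for all $m\ge M$, $N\ge1$ and $k\ge C_1m/\sqrt M$. The probability that $|\C|\le N$ and that some removable set $B$ satisfies $|B|\le m$ and $\partial(B,\C\setminus B)\ge k$ is at most
\[
CM^{-1/2}\sqrt{N/m}\;e^{-ck^2/m}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: two distinct clusters.} For $k\ge\sqrt m$, let $\Sigma(k)$ be the expected number of ordered pairs of neighbours $(x,y)$ such that
\[
x\in\C,\qquad y\notin\C,\qquad|\C|\le N,\qquad|\C_y|\le m,\qquad\partial(\C_y,\C)\ge k.
\]
We claim that
\begin{equation}\label{eq:Sigma}
\Sigma(k)\le C\sqrt{N/m}\;e^{-ck^2/m}.
\end{equation}
All edges between $\C_y$ and $\C$ are closed, so
\[
\Phi_{G\setminus\C}(\C_y)-\Phi_G(\C_y)=p\,\partial(\C_y,\C).
\]
For each pair counted by $\Sigma(k)$, one of the two terms on the left therefore has modulus at least $pk/2$.

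For the first term we condition on $\C$. The edges of $G\setminus\C$ keep their original law, so Lemma~\ref{lem:mart} bounds the contribution by
\[
D\,\E[|\C|\one_{\{|\C|\le N\}}]\cdot Cm^{-1/2}e^{-ck^2/m}.
\]

For the second term, call a cluster $B$ \emph{atypical} if $|B|\le m$ and $|\Phi_G(B)|\ge pk/2$. We apply the mass-transport principle to
\[
\phi(u,y)=\sum_{x\sim y}\one\big\{x\in\C_u,\ y\notin\C_u,\ |\C_u|\le N,\ \C_y\text{ is atypical}\big\}.
\]
This bounds the contribution by
\[
\E\Big[\one_{\{\C\text{ is atypical}\}}\sum_{x\sim o,\ x\notin\C}|\C_x|\one_{\{|\C_x|\le N\}}\Big]\le C\sqrt N\;\Pf(\C\text{ is atypical}),
\]
where we conditioned on $\C$ and used \eqref{eq:moments} in $G\setminus\C$. By Lemma~\ref{lem:mart}, the last probability is at most $Cm^{-1/2}e^{-ck^2/m}$. This proves \eqref{eq:Sigma}.

\textbf{Step 2: removable sets.} Put $\beta=\eps/(1-p)$, and fix disjoint finite sets $S\ni o$ and $B$. We compare two events. The first is that $\C$ has vertex set $S\cup B$ and $B$ is removable. The second is that $S$ and $B$ are the vertex sets of two open clusters. They impose the same conditions on all edges except those between $S$ and $B$. In the first event these edges are weak or closed, with at least one weak, and in the second they are all closed. The probability of the first event is thus that of the second multiplied by
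\[
(1+\beta)^{\partial(B,S)}-1\le\beta\,\partial(B,S)\,e^{\beta\partial(B,S)}.
\]
The factor $\partial(B,S)$ counts the pairs of neighbours $(x,y)\in S\times B$. We sum over $S$ and $B$, grouping the terms with $\partial(B,S)\in[ik,(i+1)k)$. The expected number of removable sets as in the statement, on the event $|\C|\le N$, is then at most
\[
\beta\sum_{i\ge1}e^{2\beta ik}\,\Sigma(ik)\le C\eps\sqrt{N/m}\sum_{i\ge1}\exp\big(2\beta ik-ci^2k^2/m\big).
\]
Here \eqref{eq:Sigma} applies because $k\ge m/\sqrt M\ge\sqrt m$. If $C_1$ is large enough, then $2\beta k\le ck^2/(2m)$, and the last sum is at most $Ce^{-ck^2/(2m)}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:large}}

Take $a$ and $b$ from Lemma~\ref{lem:medium}, and let $\mathcal R=\{\ell M\le|\C|\le\ell^3M\}$. We call an event \emph{negligible} if, for every $R$, its intersection with $\mathcal R$ has probability at most $C_RM^{-1/2}\ell^{-R}$, uniformly in $M$ and $\ell$. Since $\Pf(\mathcal R)\le CM^{-1/2}$, we may assume that $\ell$ is large. We set
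\[
s=(\log\ell)^{2/3}\qquad\text{and}\qquad\lambda=\ell^{1/10}.
\]
The point of the first choice is that $e^{-cs^2}$ is smaller than any power of $\ell$, while $e^{Cs}=\ell^{o(1)}$.

\paragraph{Step 1: many far sides of size comparable to $M$.}
Suppose that a medium blob $\mathsf b$, other than that of $o$, has just been added to the explored set $U$, and let $B$ be its branch. The set $B\setminus\mathsf b$ is the union of the open clusters of $G\setminus(U\cup\mathsf b)$ that are reached by weak edges from $\mathsf b$. At most $DbM$ edges leave $\mathsf b$. By \eqref{eq:moments}, for any $b'\ge1$, the conditional expectation of $|B\setminus\mathsf b|\wedge b'M$ is at most
\[
DbM\cdot\bar\eps\cdot C\sqrt{b'M}\le Cb\sqrt{b'}\,M.
\]
By Markov's inequality, we can therefore fix a constant $b_1>b$ such that $|B|\le b_1M$ with conditional probability at least $1/2$.

We now divide the exploration into \emph{trials}. A trial begins whenever a medium blob other than that of $o$ is added and no trial is in progress. Let $B$ be the branch of this blob, and let $U$ be the set explored just before it. The trial ends as soon as more than $b_1M$ vertices of $B$ have been found, or $B$ has been completely explored.

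If $|B|\le b_1M$, we also reveal at the end of the trial the states of the remaining edges between $B$ and $U$. Both endpoints of these edges have been explored, so this does not affect the rest of the exploration or any later trial. The trial is \emph{successful} if $|B|\le b_1M$ and at least one of the following holds:
\begin{enumerate}[(i)]
\item the edge through which $B$ was entered is the only open edge between $B$ and $U$;
\item $\partial(B,U)\ge s\sqrt M$.
\end{enumerate}
Before this last revelation, every edge between $B$ and $U$ other than the entry edge is either known to be closed or known only not to be firm. Since $1-\bar\eps\ge e^{-\eps/(1-p)}$, each trial is successful with conditional probability at least
\[
\pi_0=\tfrac12e^{-s/(1-p)},
\]
given everything revealed up to its beginning. The branches of distinct successful trials are disjoint.

Apply Lemma~\ref{lem:medium} with $L=2^i\ell$ and sum over $i\ge0$. Outside a negligible event, $\C$ contains at least $\ell/(2b)$ medium blobs. At most $b_1/a+1$ medium blobs are added during any one trial, so there are then at least $J=\lfloor c\ell\rfloor$ trials.

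The first trial takes place only if $|\C|\ge aM$, which has probability at most $CM^{-1/2}$. By the Chernoff bound for binomial variables, the probability that $J$ trials take place and fewer than $\pi_0J/2$ of them succeed is thus at most $CM^{-1/2}e^{-\pi_0J/8}$. This is negligible, because $\pi_0J=\ell^{1-o(1)}$.

Branches are removable, and $U\subset\C\setminus B$. Lemma~\ref{lem:contact}, with $m=b_1M$, $N=\ell^3M$ and $k=s\sqrt M$, therefore shows that the existence of a successful trial satisfying (ii) is negligible. For a successful trial satisfying (i), the branch is the far side of a weak bridge. We conclude that, outside a negligible event,
\begin{equation}\label{eq:farsides}
\text{there are at least $\ell^{19/20}$ disjoint far sides of weak bridges with sizes in $[aM,b_1M]$.}
\end{equation}

\paragraph{Step 2: many attached pieces.}
We now condition on the states of all edges, on the event $\mathcal R$, and use the colours. Each of the far sides in \eqref{eq:farsides} has no green vertex with probability at least $(1-1/M)^{b_1M}\ge4^{-b_1}$, independently of the others. Except with conditional probability $\exp(-c\ell^{19/20})$, at least $c\ell^{19/20}$ of them have no green vertex, and each of those is contained in an attached piece.

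Consider next the far sides with more than $\lambda M$ vertices. The minimal ones are disjoint, so there are at most $\ell^3$ of them. Except with conditional probability $\ell^3e^{-\lambda}$, each of them contains a green vertex. In that case every attached piece has at most $\lambda M$ vertices, and so contains at most $\lambda/a$ of the far sides in \eqref{eq:farsides}.

Since $\Pf(\mathcal R)\le CM^{-1/2}$, both exceptional events are negligible. Outside a negligible event there are thus at least $c\ell^{17/20}\ge\ell^{4/5}$ attached pieces with sizes in $[aM,\lambda M]$.

Let $\mathcal B$ be the $\A$-measurable family of all pieces $B$, attached or not, such that
\[
aM\le|B|\le\lambda M\qquad\text{and}\qquad\partial(B,\K)<C_1\lambda\sqrt M.
\]
We apply Lemma~\ref{lem:contact} with $m=\lambda M$, $N=\ell^3M$ and $k=C_1\lambda\sqrt M$. It shows that, outside a negligible event, all attached pieces with sizes in $[aM,\lambda M]$ belong to $\mathcal B$. Hence the event
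\begin{equation}\label{eq:few}
\Xi:=\sum_{B\in\mathcal B}\xi_B<\ell^{4/5}
\end{equation}
is negligible.

\paragraph{Step 3: from attached pieces to the variance.}
By \eqref{eq:q}, we have $1-q_B\ge c/\lambda$ for every $B\in\mathcal B$. On the $\A$-measurable event $\{\V(aM,\lambda M)<\ell^{1/2}\}$, it follows that
\[
Q:=\sum_{B\in\mathcal B}q_B\le C\ell^{3/5}.
\]
Let $i=\lfloor\ell^{4/5}\rfloor-1$. We order $\mathcal B$, condition on its first attached piece, and use Lemma~\ref{lem:coins}. On the same event, and for large $\ell$, this gives
\[
\Pf(\Xi\ge i+1\mid\A)\le\Pf(\Xi\ge1\mid\A)\,\frac{Q^i}{i!}\le\Pf(\Xi\ge1\mid\A)\,e^{-i}.
\]
Moreover, $\Xi\ge1$ implies $|\C|\ge aM$. Therefore
\[
\Pf\big(\V(aM,\lambda M)<\ell^{1/2},\ \Xi\ge\ell^{4/5}\big)\le CM^{-1/2}e^{-i}.
\]
As the event \eqref{eq:few} is negligible, so is $\{\V(aM,\lambda M)<\ell^{1/2}\}$. \qed

\subsection{Proof of Proposition~\ref{prop:small}}

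We may assume that $N\ge3$. Since $\eps=p$, no edge is firm and every blob is a single vertex. When a vertex $y\ne o$ is added in the exploration of Section~\ref{sec:explore}, each of its edges other than the entry edge is either known to be closed or still undetermined. With conditional probability at least $(1-p)^D$ they are all closed, in which case $y$ is a leaf of $\C$.

This can be decided before another vertex is added, or at that moment. Indeed, we continue the exploration from $y$, and if no new vertex is reached from $y$, we reveal the remaining edges from $y$ to $U$. By the Chernoff bound, there is $c_1>0$ such that, except with probability $Ce^{-cN}$, the event $|\C|\ge N$ implies that $\C$ has at least $c_1N$ leaves other than $o$.

Among these leaves we can choose $c_1N/D$ whose neighbours in $\C$ are distinct. None of these neighbours is itself a leaf, because $|\C|\ge3$. Each chosen leaf is not green and has a green neighbour with probability $1/4$, independently of the others. Green vertices of $\C$ belong to the core, so such a leaf is an attached piece. Hence there is $c_2>0$ such that, except with probability $Ce^{-cN}$, the event $|\C|\ge N$ implies that there are at least $c_2N$ attached pieces of size one.

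By \eqref{eq:q}, every piece of size one satisfies $1-q_B\ge c_3:=(1-p)/(1-p+pD)$. If $\V(1,1)<c_2c_3N/(2e)$, then the sum of $q_B$ over these pieces is less than $c_2N/(2e)$. By Lemma~\ref{lem:coins} and the Chernoff bound, the conditional probability given $\A$ that at least $c_2N$ of them are attached is then at most $2^{-c_2N}$. This completes the proof. \qed

\section{Conditioning on the size}\label{sec:conditioning}

For $\delta\in(0,1)$, we write
\[
\Pf^{=n}=\Pf(\,\cdot\mid|\C|=n)\qquad\text{and}\qquad\Pf^{n,\delta}=\Pf\big(\,\cdot\mid n\le|\C|\le(1+\delta)n\big).
\]

\begin{lemma}\label{lem:transfer}
Assume \eqref{eq:RV} and let $r\ge0$. There is $C<\infty$ such that, for all large $n$, all $\delta\in(0,1)$ and all observables $F$ of order $r$,
\[
\big|\E^{=n}[F]-\E^{n,\delta}[F]\big|\le C\delta.
\]
\end{lemma}

\begin{proof}
Let $n\le k\le(1+\delta)n$, and write $u_1(k)=\Pf(|\C|=k)$. By Theorem~\ref{thm:smooth}, both $|u_F(k)-u_F(n)|$ and $|u_1(k)-u_1(n)|$ are at most $C\delta n^{-3/2}$. By Theorem~\ref{thm:size}(b) and Assumption~\ref{ass}, we have $u_1(k)\ge cn^{-3/2}$ when $n$ is large. Since $|u_F|\le u_1$, it follows that
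\[
\big|\E^{=k}[F]-\E^{=n}[F]\big|=\Big|\frac{u_F(k)}{u_1(k)}-\frac{u_F(n)}{u_1(n)}\Big|\le C\delta.
\]
It remains to average over $k$.
\end{proof}

Under the hypothesis of either Theorem~\ref{thm:ISE} or Theorem~\ref{thm:CRT}, the total mass $|\C|/n$ converges in law to $\zeta$ under $\Pf(\,\cdot\mid|\C|\ge n)$. This is \eqref{eq:RV}, so Lemma~\ref{lem:transfer} applies. As $\zeta$ has no atoms, the rescaled cluster converges under $\Pf^{n,\delta}$ to $\I^{\ge1}$, respectively $\T^{\ge1}$, conditioned on $\zeta\le1+\delta$. By the description in Section~\ref{sec:limits}, these limits converge in turn to $\I^{=1}$ and $\T^{=1}$ as $\delta\downarrow0$.

\begin{proof}[Proof of Theorem~\ref{thm:CRT}]
Write $\mathcal X_n$ for the rescaled cluster. Let $\mathbf D_r$ be the matrix of distances in $\mathcal X_n$ between $o,X_1,\dots,X_r$. Let $\rho_r$ be the largest distance from a point of $\mathcal X_n$ to the set $\{X_1,\dots,X_r\}$.

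The graph distance and the effective resistance between two vertices are determined by the union of the open self-avoiding paths between them. Hence $\varphi(\mathbf D_r)$ is an observable of order $r$ for any $\varphi$ with values in $[-1,1]$, and so is $\one_{\{\rho_r\le\eta\}}$ for any $\eta>0$.

GHP convergence implies the convergence in law of $(\mathbf D_r,\rho_r)$, as one sees by embedding the spaces in a common metric space. We use this under $\Pf^{n,\delta}$, letting $n\to\infty$ and then $\delta\downarrow0$. By Lemma~\ref{lem:transfer}, the matrix $\mathbf D_r$ converges under $\Pf^{=n}$ to its analogue for $\T^{=1}$, and
\begin{equation}\label{eq:cover}
\limsup_{n\to\infty}\Pf^{=n}(\rho_r>\eta)\le\Pf\big(\rho_r(\T^{=1})\ge\eta\big).
\end{equation}
The right-hand side tends to zero as $r\to\infty$, because $\T^{=1}$ is compact and its measure has full support.

Let $\mathcal X_n^{r}$ be the subspace $\{o,X_1,\dots,X_r\}$, equipped with the empirical measure of $X_1,\dots,X_r$. For fixed $r$, it converges in law under $\Pf^{=n}$ to the corresponding sample of $\T^{=1}$. That sample converges to $\T^{=1}$ as $r\to\infty$. It remains to compare $\mathcal X_n^r$ with $\mathcal X_n$.

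Suppose that $\rho_{r'}\le\eta$ and let $r>r'$. Then $\mathcal X_n^r$ is within Hausdorff distance $\eta$ of $\mathcal X_n$. Moreover, the first $r'$ points determine a partition of $\mathcal X_n$ into at most $r'$ cells of diameter at most $2\eta$. By Chebyshev's inequality, the empirical masses of these cells converge in probability to their true masses as $r\to\infty$, uniformly in $n$. The Prokhorov distance between the two measures is therefore at most $3\eta$, with probability tending to one as $r\to\infty$, uniformly in $n$. Together with \eqref{eq:cover}, this shows that the GHP distance between $\mathcal X_n$ and $\mathcal X_n^r$ tends to zero in probability as $n\to\infty$ and then $r\to\infty$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ISE}]
Let $\varphi:(\R^d)^r\to[-1,1]$ be continuous. Then $F=\varphi(\bX/(\sigma n^{1/4}))$ is an observable of order $r$, and $\E^{=n}[F]=\E^{=n}[\int\varphi\,d\mu_n^{\otimes r}]$. By \eqref{eq:SB} and the discussion above,
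\[
\lim_{\delta\downarrow0}\lim_{n\to\infty}\E^{n,\delta}[F]=\E\Big[\int\varphi\,d(\I^{=1})^{\otimes r}\Big].
\]
By Lemma~\ref{lem:transfer}, $\E^{=n}[F]$ has the same limit. Under $\Pf^{=n}$, the measure $\mu_n$ is a probability measure, and we have shown that all its moment measures converge weakly to those of $\I^{=1}$. The case $r=1$ gives tightness, and the moment measures determine the law of a random probability measure. This proves the first assertion.

For the second, we repeat the proof of Theorem~\ref{thm:CRT} with the rescaled Euclidean distance, replacing $\mathbf D_r$ by the rescaled positions of $X_1,\dots,X_r$. The indicator $\one_{\{\rho_r\le\eta\}}$ is again an observable, so \eqref{eq:cover} holds with the support of $\I^{=1}$ in place of $\T^{=1}$. The measure $\mu_n$ and its support are then approximated, as before, by the empirical measure of the sample and its support.
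\end{proof}

\appendix

\section{Technical lemmas}

\begin{lemma}\label{lem:A1}
Let $M\ge M_0$ and $0<a<1<b$, and let $Z$, $\vartheta$ and $\psi$ be as in the proof of Lemma~\ref{lem:medium}. Then
\[
\E[e^{\vartheta\psi(Z)}-1]\le C\vartheta\sqrt M\,(\sqrt a+1/b),
\]
where $C$ does not depend on $a$, $b$ or $M$.
\end{lemma}

\begin{proof}
By Assumption~\ref{ass}, we have $\chi:=\E[Z]\le C_0\sqrt M$, so $4\vartheta\chi^2\le1/2$. By \eqref{eq:tree}, we have $\E[Z^k]\le2^kk!\,\chi^{2k-1}$ for $k\ge2$. Hence
\[
\E[Z^2e^{2\vartheta Z}]\le4\chi^3\sum_{k\ge0}(k+1)(k+2)(4\vartheta\chi^2)^k\le CM^{3/2}.
\]
If $Z\le bM$, then $\psi(Z)=Z\wedge aM\le1/\vartheta$. If $Z>bM$, then $\psi(Z)\le2Z\le2Z^2/(bM)$. Using $e^x-1\le xe^x$ and \eqref{eq:moments}, we obtain
\[
\E[e^{\vartheta\psi(Z)}-1]\le\vartheta\Big(e\,\E[Z\wedge aM]+\frac2{bM}\E[Z^2e^{2\vartheta Z}]\Big)\le C\vartheta\sqrt M\,(\sqrt a+1/b).\qedhere
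\]
\end{proof}

\begin{lemma}\label{lem:A2}
Let $(W_t)_{t\ge0}$ be non-negative and adapted to a filtration $(\mathcal F_t)_{t\ge0}$. Let $T$ be a stopping time, and let $\alpha>0$. Suppose that $\E[e^{W_t}-1\mid\mathcal F_{t-1}]\le\alpha\one_{\{T\ge t\}}$ for all $t\ge1$. Then for all $k\ge0$,
\[
\E[e^{W_0+\dots+W_k}-1]\le\big(\E[e^{W_0}-1]+\alpha\,\E[T\wedge k]\big)e^{\alpha k}.
\]
\end{lemma}

\begin{proof}
Write $w_k$ for the left-hand side. Conditioning on $\mathcal F_{k-1}$ gives
\[
w_k\le w_{k-1}+\alpha\,\E\big[e^{W_0+\dots+W_{k-1}}\one_{\{T\ge k\}}\big]\le(1+\alpha)w_{k-1}+\alpha\,\Pf(T\ge k).
\]
The result follows by induction, since $\sum_{t=1}^k\Pf(T\ge t)=\E[T\wedge k]$.
\end{proof}

\end{document}
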